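\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\renewcommand{\O}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\Y}{\mathcal Y}
\newcommand{\V}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}

\begin{document}
\title{Diagonal subschemes and Hodge structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth variety $X$ has the \emph{diagonal property} (D) if a section of some
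bundle of rank $\dim(X)$ on $X\times X$ cuts out the diagonal. Pragacz,
Srinivas and Pati showed that every smooth projective surface acquires (D) after
blowing up points.

We prove that, for Hodge theory, surfaces are the only source of (D). If a
complex projective manifold has (D), then its algebra of holomorphic forms is
generated by $1$-forms and $2$-forms, and all its Hodge structures occur, up to
twist, in the powers of one surface. This determines exactly which Hodge
structures occur in varieties with (D). The same conclusions hold whenever an odd
multiple of the diagonal class is an integral polynomial in Chern classes.

It follows that no smooth projective variety dominating a very general
hypersurface of large degree and dimension $\geq 3$ has (D). We also show that
(D) fails for every affine open subset of such a hypersurface. This gives the
affine examples conjectured by Pragacz, Srinivas and Pati, and a negative answer
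to their question on projective modules.

The main tool is an $\ell$-adic lattice in Hodge cohomology which is preserved by
Adams operations and by Fourier--Mukai transforms. It exists however bad the
reduction at $\ell$ may be.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A formula for the diagonal of a variety in terms of vector bundles gives access
to its whole cohomology ring. Ellingsrud and Str{\o}mme \cite{ES}, Beauville
\cite{Be1} and Markman \cite{Mk} found generators for the cohomology of moduli
spaces of sheaves on curves and surfaces in this way. The simplest possible
formula was singled out by Pragacz, Srinivas and Pati \cite{PSP}. A smooth
variety $X$ of dimension $n$ has the \emph{diagonal property}, or (D), if the
diagonal $\Delta\subset X\times X$ is the zero scheme of a section of a vector
bundle of rank $n$. Throughout, varieties are irreducible, and are defined over
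$\C$ unless another field is named.

Curves and the flag varieties $SL_n/P$ have (D), and the property passes to
products. Theorem 1 of \cite{PSP} says that every smooth projective surface has a
blow-up with (D). Jacobians \cite{Deb} and symmetric products of curves \cite{BS}
have it too. In dimension $\geq3$, failure of (D) has been shown for special
classes of varieties. These include odd dimensional quadrics and many varieties
with Picard group $\Z$ \cite{PSP}, certain abelian varieties \cite{Deb}, and flag
manifolds of other types \cite{KP}, \cite{Ka}. The examples suggest the following
question:

\medskip

``Can a variety with (D) have cohomology which does not come from curves and
surfaces?''

\medskip

\noindent
Our main result says that, at the level of Hodge structures, it cannot.

\begin{theorem}\label{main}
Let $X$ be a smooth projective variety with {\rm (D)}.
\begin{enumerate}
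\item[(a)] The algebra $\bigoplus_k H^0(X,\Omega^k_X)$ is generated by $1$-forms
and $2$-forms.
\item[(b)] There is a smooth projective surface $\Sigma$ such that every Hodge
structure $H^m(X,\Q)$ is a direct summand of a finite sum of Tate twists of
cohomology groups of powers of $\Sigma$. More precisely, $H^*(X,\Q)$ lies in the
tensor category generated by $H^1(X,\Q)$, $H^2(X,\Q)$ and the largest sub-Hodge
structure of $H^3(X,\Q)$ of type $\{(2,1),(1,2)\}$.
\item[(c)] If $H^i(X,\Q)$ is spanned by algebraic classes for $i\leq4$, then it
is so for all $i$.
\end{enumerate}
\end{theorem}

Products of blown-up surfaces have (D), so (b) cannot be improved:

\begin{corollary}\label{exact}
An irreducible rational Hodge structure occurs, up to twist, in the cohomology of
a smooth projective variety with {\rm (D)} if and only if it occurs, up to twist,
in the cohomology of a product of smooth projective surfaces.
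\end{corollary}

We prove Theorem~\ref{main} under a much weaker hypothesis. Let $\nu(X)$ be the
least positive integer $\nu$ such that $\nu[\Delta]\in H^{2n}(X\times X,\Q)$ is a
polynomial with integer coefficients in Chern classes of algebraic vector bundles
on $X\times X$. Grothendieck's formula
$$
c_n(\O_\Delta)=(-1)^{n-1}(n-1)!\,[\Delta]
$$
(\cite{F}, Example 15.3.1) shows that $\nu(X)$ divides $(n-1)!$. If (D) holds,
then $\nu(X)=1$. The same is true for the moduli spaces mentioned above and, by
the Thom--Porteous formula, whenever $\Delta$ is a degeneracy locus of the
expected codimension of a map of bundles.

\begin{theorem}\label{general}
Let $X$ be a smooth projective variety, and let $k\geq3$ be an integer such that
$(k-1)!$ does not divide $\nu(X)$.
\begin{enumerate}
\item[(a)] The algebra of holomorphic forms on $X$ is generated in degrees $<k$.
\item[(b)] $H^*(X,\Q)$ lies in the tensor category generated by those of its
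sub-Hodge structures whose types $(p,q)$ all satisfy $p<k$ and $q<k$.
\end{enumerate}
Moreover, all the conclusions of Theorem~\ref{main} hold if $\nu(X)$ is odd.
\end{theorem}

Thus the method of the diagonal, in its integral form, can only apply to
varieties whose Hodge structures come from surfaces. In particular, the blow-up
theorem of \cite{PSP} has no analogue in higher dimensions, even if blow-ups are
replaced by arbitrary dominant maps.

\begin{theorem}\label{fails}
Let $X$ be a smooth projective variety of dimension $n\geq3$.
\begin{enumerate}
\item[(a)] If $h^{n,0}(X)\neq0$ and $h^{k,0}(X)=0$ for $0<k<n$, then every smooth
projective variety $X'$ birational to $X$ has $\nu(X')=(n-1)!$, and so fails to
have {\rm (D)}. This applies to strict Calabi--Yau manifolds.
\item[(b)] If $X\subset\bP^{n+1}$ is a very general hypersurface of degree
$\geq n+2$, then no smooth projective variety with {\rm (D)}, of any dimension,
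admits a dominant rational map to $X$.
\item[(c)] If $X$ is a complete intersection in projective space, other than a
linear space or a quadric, then $X$ does not have {\rm (D)}.
\end{enumerate}
\end{theorem}

Section 5 of \cite{PSP} conjectures that (D) fails for some smooth affine variety
in each dimension $\geq3$. It also asks whether, for a smooth affine algebra $A$
of dimension $n$ and an extension $K$ of the ground field, the ideal of a
$K$-point is always a quotient of a projective $A\otimes K$-module of rank $n$.
For algebraically closed $K$ this follows from Murthy's work \cite{Mu}. The next
theorem proves the conjecture and answers the question.

\begin{theorem}\label{affine}
Let $X$ be a smooth projective variety of dimension $n\geq3$, carrying a
holomorphic $n$-form which is not a sum of products of holomorphic forms of lower
degree. Let $U=\Spec A$ be any nonempty affine open subset of $X$, let $K=\C(X)$,
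and let $M$ be the kernel of the multiplication map $A_K=A\otimes_\C K\to K$.

If an $M$-primary ideal is a quotient of a projective $A_K$-module of rank $n$,
then its colength is divisible by $(n-1)!$. In particular $M$ is not such a
quotient, and $U$ does not have {\rm (D)}.
\end{theorem}

For example, one may take $U=\{x_1^d+\cdots+x_{n+1}^d=1\}$ with $d\geq n+2$.

\smallskip

The proofs rest on a comparison of two factorials. Modulo products, $c_j(V)$ is
$\pm(j-1)!\ch_j(V)$. We show that $\ch_j(V)$, acting as a correspondence on
$k$-forms, has denominator at most $(j-k)!$ with respect to a suitable lattice.
The ratio of these two numbers is divisible by $(k-1)!$. So a polynomial in Chern
classes cannot act as the identity on a new form of degree $k\geq3$.

The lattice must be compatible with the Hodge bigrading, so we construct it
$\ell$-adically, from Hochschild homology. The prime which matters for (D) is
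$\ell=2$, where $X$ may have bad reduction and no regular model is known to
exist. We therefore use all integral models at once.

Several ingredients have well-known ancestors. Divisibility of Chern classes by
factorials goes back to Bott and Adams \cite{Ad}, and Debarre \cite{Deb} used it
to study (D) on abelian varieties. Flattening serves as a substitute for
resolution of singularities in the $K$-theoretic work of Kerz and Strunk
\cite{KS}. The Mumford--Tate argument for Theorem~\ref{fails}(b) is due to Deligne
\cite{De}; see also Schoen \cite{Sch}. The closest result to
Theorem~\ref{general} that we know is in the work of Martin and Vial \cite{MV}.
They study rational decompositions of the diagonal as a polynomial in cycles of
\emph{small codimension}, and relate these to the degrees in which the algebra of
forms is generated. Here Chern classes of all codimensions are allowed, and the
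bound on the degrees is forced by integrality alone.

\section{Preliminaries on (D)}

\subsection{Conventions}
Let $X$ be smooth and projective of dimension $n\geq1$, and write
$H=H^*(X,\C)=\bigoplus H^{a,b}$. We identify $H^{a,b}$ with $H^b(X,\Omega^a_X)$,
inserting powers of $2\pi i$ so that Chern classes and the integral $\int_X$
agree with their algebraic counterparts. A class $Z$ on $X\times X$ acts on $H$
by
$$
Z_*\gamma=p_{1*}(Z\cdot p_2^*\gamma).
$$
If $Z$ has type $(j,j)$, then $Z_*$ maps $H^{a,b}$ to $H^{a+j-n,\,b+j-n}$.

A subspace of $H$ is \emph{stable} if it is preserved by $Z_*$ for every
algebraic class $Z$. A stable subspace is closed under multiplication by
algebraic classes. Subalgebras contain $1$, so a stable subalgebra contains all
algebraic classes.

A class is \emph{decomposable} if it is a sum of products of two classes of
positive degree. A decomposable class of type $(k,0)$ is a sum of products of
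holomorphic forms of positive degree.

A \emph{Chern polynomial} is a class in $H^{2n}(X\times X,\Q)$ which is a
polynomial with integer coefficients in Chern classes of algebraic vector bundles
on $X\times X$. Thus $\nu(X)[\Delta]$ is a Chern polynomial.

Hodge structures are rational, polarizable, and direct sums of pure ones. They
form a semisimple category. The \emph{tensor category generated} by a family of
them is the smallest class which contains the family and $\Q(1)$, and is closed
under isomorphisms, direct sums, direct summands, tensor products and duals.

\subsection{The linear part of a Chern polynomial}

\begin{lemma}\label{linear}
Let $Z$ be a Chern polynomial. There is an operator on $H$ of the form
\begin{equation}\label{theta}
\Theta(\gamma)=\sum_t\,(j_t-1)!\;a_t\cdot\ch_{j_t}(V_t)_*\gamma
\end{equation}
with the properties below. Here the sum is finite, $1\leq j_t\leq n$, each $V_t$
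is a vector bundle on $X\times X$, and $a_t\in H^{2n-2j_t}$ is an integral
polynomial in Chern classes of vector bundles on $X$. For $m\geq1$ and
$\gamma\in H^{2n-m}$:
\begin{enumerate}
\item[(i)] if $\gamma$ is orthogonal to all decomposable classes, then
$Z_*\gamma=\Theta(\gamma)$;
\item[(ii)] if $S\subset H$ is a stable subalgebra containing $H^e$ for all
$e>2n-m$, then $Z_*\gamma-\Theta(\gamma)\in S$.
\end{enumerate}
For $Z=c_n(\E)$ and any point $x_0\in X$, one can take
\begin{equation}\label{theta1}
\Theta(\gamma)=\sum_{j=1}^n(-1)^{j-1}(j-1)!\;
c_{n-j}(\E_{|X\times\{x_0\}})\cdot\ch_j(\E)_*\gamma .
\end{equation}
\end{lemma}
\begin{proof}
For a bundle $V$ on $X\times X$, put $V^0=p_1^*(V_{|X\times\{x_0\}})$ and
$u_j(V)=\ch_j(V)-\ch_j(V^0)$. Thus $u_j(V)$ is the sum of the K\"unneth
components of $\ch_j(V)$ which have positive degree in the second factor.
Newton's identities give
$$
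c(V)=c(V^0)\cdot\exp\Bigl(\sum_{j\geq1}(-1)^{j-1}(j-1)!\,u_j(V)\Bigr).
$$
Substitute this in $Z$ and sort the terms by their degree in the $u_j$'s. In the
linear terms, replace $u_j(V)$ by its definition. We obtain
$$
Z=p_1^*z+\sum_t(j_t-1)!\;p_1^*a_t\cdot\ch_{j_t}(V_t)+Z',
$$
where $z\in H^{2n}$, and $j_t,a_t,V_t$ are as in the statement. The class $Z'$ is
a rational linear combination of products
$$
p_1^*a\cdot u_{i_1}(W_1)\cdots u_{i_s}(W_s),\qquad s\geq2,
$$
with $a$ algebraic and $W_1,\ldots,W_s$ vector bundles. Since $m\geq1$, we have
$(p_1^*z)_*\gamma=z\int_X\gamma=0$. So $Z_*\gamma-\Theta(\gamma)=Z'_*\gamma$.

Let $m'>0$. By Poincar\'e duality, the component of $u_i(W)$ in
$H\otimes H^{m'}$ is a sum of terms $y\otimes e$ with $e\in H^{m'}$ and
$y\in\ch_i(W)_*(H^{2n-m'})$. Hence $Z'_*\gamma$ is a linear combination of
classes
$$
\Bigl(\int_Xe_1\cdots e_s\,\gamma\Bigr)\;a\,y_1\cdots y_s ,
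$$
where $e_r\in H^{m_r}$, $y_r\in\ch_{i_r}(W_r)_*(H^{2n-m_r})$, $m_r>0$ and
$\sum m_r=m$. In case (i) the integrals vanish, since $s\geq2$. In case (ii) we
have $m_r<m$, so every $y_r$ lies in $S$, and so does $a\,y_1\cdots y_s$.
\end{proof}

\section{A lattice in Hodge cohomology}

Let $\ell$ be a prime, $F$ a finite extension of $\Q_\ell$, and $R$ its ring of
integers. Let $Y$ be a smooth projective geometrically irreducible variety over
$F$. Put $H_F^{a,b}=H^b(Y,\Omega^a_{Y/F})$ and $H_F=\bigoplus H_F^{a,b}$. For
$m\geq1$, let $\psi^m$ be the operator on $H_F$ which multiplies $H_F^{a,b}$ by
$m^a$. For a vector bundle $V$ on $Y\times Y$, put
$$
\Phi_V(x)=\ch(V)_*\bigl(x\cdot\td(Y)\bigr).
$$

\begin{proposition}\label{lattice}
There is an $R$-subalgebra $\Lambda\subset H_F$ such that:
\begin{enumerate}
\item[(i)] $\Lambda$ is a finitely generated $R$-module which spans $H_F$, and it
is homogeneous for the grading by $a-b$;
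\item[(ii)] $\psi^m(\Lambda)\subset\Lambda$ for all $m\geq1$;
\item[(iii)] $\ch(W)\in\Lambda$ for every vector bundle $W$ on $Y$;
\item[(iv)] $\Phi_V(\Lambda)\subset\Lambda$ for every vector bundle $V$ on
$Y\times Y$.
\end{enumerate}
\end{proposition}

\subsection{Facts on Hochschild homology}
For a flat separated $R$-scheme $\Y$ of finite type, let $\HH_*(\Y)$ be its
Hochschild homology over $R$. It is the hyperhomology of the sheafification of
the Hochschild complex $C_i(A)=A^{\otimes_R(i+1)}$, and it can be computed from
the \v Cech complex of a finite affine cover \cite{WG}. Hence
$\HH_*(\Y)\otimes_RF=\HH_*(\Y_F)$. We use four standard facts.

\smallskip

(H1) The shuffle product makes $\HH_*(\Y)$ a graded $R$-algebra, contravariant in
$\Y$. For $m\geq1$, the $m$-th convolution power of the identity is a natural
endomorphism of the Hochschild complex of a commutative algebra
(\cite{Lo}, \S4.5). It is defined over $\Z$. On $C_i(A)$ it is a sum of $m^i$
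permutations of the last $i$ factors, each multiplied by its sign.

\smallskip

(H2) On $Y$, the map
$f_0\otimes\cdots\otimes f_i\mapsto\frac1{i!}f_0\,df_1\wedge\cdots\wedge df_i$ is
a multiplicative quasi-isomorphism from the Hochschild complex to
$\bigoplus_i\Omega^i_{Y/F}[i]$ (Hochschild--Kostant--Rosenberg; see \cite{Lo},
\cite{Ca}). It identifies $\HH_d(Y)$ with $\bigoplus_{a-b=d}H_F^{a,b}$. By the
description in (H1), it carries the $m$-th convolution power to $\psi^m$.

\smallskip

(H3) $\HH_*(\Y)$ is naturally isomorphic to the Hochschild homology of the
$R$-linear dg category $\Perf(\Y)$ of perfect complexes. This is Keller's theorem
\cite{Ke1}. It is stated there over a field, and it holds over $R$ for the same
reason: the two theories agree on affine schemes by Morita invariance, and both
satisfy Zariski descent, the second by the localization theorems of \cite{TT} and
\cite{Ke2}. So $R$-linear dg functors between categories of perfect complexes act
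on $\HH_*$, compatibly with composition, and a perfect complex has a class in
$\HH_0$.

\smallskip

(H4) Under (H2) and (H3), the class of a bundle $W$ on $Y$ is $\ch(W)$
(\cite{Ca}, Theorem 4.5). The functor $P\mapsto Rp_{1*}(V\otimes p_2^*P)$ acts on
$H_F$ by $\Phi_V$, and the functor $R\Gamma(Y,-)$ acts by
$x\mapsto\int_Yx\cdot\td(Y)$. These are cases of the Riemann--Roch formula for
integral transforms on Hochschild homology (\cite{Ra}, Theorem 2 and \S2.2; see
also \cite{MS}, Theorem 1.2).

\subsection{Construction of the lattice}

\begin{proof}[Proof of Proposition~\ref{lattice}]
A \emph{model} of $Y$ is an integral projective flat $R$-scheme $\Y$ with an
isomorphism $\Y_F\cong Y$. We impose no condition on its singularities. Any two
models are dominated by a third, namely the closure of the diagonal of $Y$ in
their product. Define
$$
\Lambda=\bigcup_{\Y}\ \operatorname{Im}\bigl(\HH_*(\Y)\to\HH_*(Y)=H_F\bigr),
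$$
where $\Y$ runs through all models. The union is directed. By (H1) and (H2),
$\Lambda$ is a homogeneous $R$-subalgebra which spans $H_F$ and satisfies (ii).

\smallskip

\emph{Finite generation.} A model $\Y$ is proper and flat over $R$, so
$R\Gamma(\Y,-)$ maps $\Perf(\Y)$ to $\Perf(R)$. The Hochschild homology of $R$
over itself is $R$. So (H3) and (H4) give $\int_Yx\cdot\td(Y)\in R$ for all
$x\in\Lambda$. Since $\Lambda$ is a ring, the bilinear form
$$
\langle x,y\rangle=\int_Yx\cdot y\cdot\td(Y)
$$
is $R$-valued on $\Lambda$. It is nondegenerate on $H_F$, by Serre duality and
because $\td(Y)$ is a unit. Choose a basis of $H_F$ inside $\Lambda$. Then
$\Lambda$ lies in the $R$-span of the dual basis, and (i) follows.

\smallskip

\emph{Proof of} (iv). Let $x\in\Lambda$ come from a model $\Y_2$. Choose any
model $\Y_1$, and extend $V$ to a coherent sheaf $\V$ on $\Y_1\times_R\Y_2$. This
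sheaf is flat over the open subset $Y\subset\Y_1$. By the flattening theorem of
Raynaud and Gruson (\cite{RG}, Part I, Th\'eor\`eme 5.2.2), there is a blow-up
$\Y_1'\to\Y_1$, with centre in the special fibre, such that the strict transform
$\V'$ of $\V$ on $\Y_1'\times_R\Y_2$ is flat over $\Y_1'$. The scheme $\Y_1'$ is
again a model, and $\V'$ extends $V$. Note that $\Y_2$ has not been changed.

If $P$ is a perfect complex on $\Y_2$, then $\V'\otimes^{L}Lp_2^*P$ has bounded
coherent cohomology and finite Tor-dimension over $\Y_1'$. As $p_1$ is proper,
the direct image of this complex is perfect (\cite{SGA6}, Exp.~III, \S4). We get
an $R$-linear dg functor
$$
\Perf(\Y_2)\to\Perf(\Y_1'),\qquad P\mapsto Rp_{1*}(\V'\otimes^{L}Lp_2^*P).
$$
By flat base change, it is compatible with restriction to the generic fibres,
where it becomes the transform with kernel $V$. By (H3) and (H4), $\Phi_V(x)$
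comes from $\HH_*(\Y_1')$, so it lies in $\Lambda$.

\smallskip

\emph{Proof of} (iii). Extend $W$ to a coherent sheaf on a model and flatten it
over that model. We obtain a vector bundle on a new model which extends $W$. Its
class in $\HH_0$ restricts to $\ch(W)$.
\end{proof}

\subsection{Leading terms}
Write $x^{a,b}$ for the component of $x\in H_F$ in $H_F^{a,b}$. Define
$$
L^{a,b}=\Bigl\{x^{a,b}\ :\ x\in\Lambda\cap\bigoplus_{i\geq0}H_F^{a+i,b+i}\Bigr\},
\qquad L=\bigoplus_{a,b}L^{a,b}.
$$

\begin{lemma}\label{leading}
Each $L^{a,b}$ is a finitely generated $R$-module spanning $H_F^{a,b}$. Moreover:
\begin{enumerate}
\item[(i)] $L$ is a ring, and contains the Chern classes of all vector bundles on
$Y$;
\item[(ii)] $a!\,x^{a,b}\in L^{a,b}$ for every $x\in\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion follows from Proposition~\ref{lattice}(i), and $L$ is a ring
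because $\Lambda$ is. Let $W$ be a bundle of rank $r$ with Chern roots
$w_1,\ldots,w_r$. The Chern character of the class $\gamma^i([W]-r)\in K_0(Y)$ is
the $i$-th elementary symmetric function of the $e^{w_j}-1$. It lies in $\Lambda$
by Proposition~\ref{lattice}(iii), and it equals $c_i(W)$ plus terms of higher
degree. This proves (i).

For (ii), we may assume that $x$ is homogeneous of degree $a-b$. The operator
$$
\sum_{i=0}^a(-1)^{a-i}\binom ai\psi^{i+1}
$$
preserves $\Lambda$. It multiplies $H_F^{e,*}$ by the $a$-th finite difference of
the polynomial $t^e$ at $t=1$. This number is $0$ for $e<a$ and $a!$ for $e=a$.
So the image of $x$ has leading term $a!\,x^{a,b}$.
\end{proof}

\subsection{Divisibility of eigenvalues}
We return to a complex variety $X$. Suppose that finitely many vector bundles on
$X$ and on $X\times X$ are given. Together with $X$, they are defined over a
finitely generated subfield $F_0\subset\C$. For any prime $\ell$, the field $F_0$
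embeds in a finite extension $F$ of $\Q_\ell$, because $\Q_\ell$ has infinite
transcendence degree. As $F$ has the cardinality of the continuum, the inclusion
$F_0\subset\C$ extends to an embedding $F\subset\C$. Then $X=Y\otimes_F\C$ for a
variety $Y$ as above, the given bundles are defined over $F$, and
$H=H_F\otimes_F\C$. We call this \emph{descending to $F$}.

If a finitely generated $R$-module spans a complex vector space, then any
endomorphism of that space which preserves the module is annihilated by a monic
polynomial over $R$. Its eigenvalues are therefore integral over $R$, and its
rational eigenvalues lie in $\Z_{(\ell)}$.

\begin{proposition}\label{key}
Let $\Theta$ be an operator of the form \eqref{theta}. Let $k\geq1$ and $b\geq0$.
Let $S\subset H$ be a stable bigraded subspace which contains $H^{n-k+i,\,b+i}$
for all $i\geq1$. If an integer $\mu$ is an eigenvalue of $\Theta$ on
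$H^{n-k,b}/S^{n-k,b}$, then $(k-1)!$ divides $\mu$.
\end{proposition}
\begin{proof}
Fix a prime $\ell$, and descend all the bundles occurring in $\Theta$ to $F$. The
subspace $S$ need not be defined over $F$.

Let $\gamma\in L^{n-k,b}$. Choose $x\in\Lambda$ of the form $\gamma+x'$, with
$x'\in\bigoplus_{i\geq1}H_F^{n-k+i,b+i}$. By the hypothesis on $S$, we have
$x\cdot\td(X)\equiv\gamma$ modulo $S$. Since $S$ is stable, for any bundle $V$ on
$Y\times Y$ we get
$$
\Phi_V(x)\equiv\sum_j\ch_j(V)_*\gamma\pmod S .
$$
The $j$-th term has type $(j-k,\,j+b-n)$, so it vanishes if $j<k$. For $j\geq k$
we apply Lemma~\ref{leading}(ii) to $\Phi_V(x)$, which lies in $\Lambda$ by
Proposition~\ref{lattice}(iv). As $S$ is bigraded, this gives
$$
(j-k)!\,\ch_j(V)_*\gamma\in L+S .
$$
By Lemma~\ref{leading}(i) and the stability of $S$, multiplication by $a_t$
preserves $L+S$. Finally,
$$
\frac{(j-1)!}{(j-k)!}=(k-1)!\binom{j-1}{k-1}.
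$$
Hence $\Theta(\gamma)\in(k-1)!\,L^{n-k,b}+S^{n-k,b}$.

Thus $\Theta/(k-1)!$ preserves the image of $L^{n-k,b}$ in $H^{n-k,b}/S^{n-k,b}$.
This image is finitely generated over $R$ and spans the quotient, so
$\mu/(k-1)!\in\Z_{(\ell)}$. The prime $\ell$ was arbitrary.
\end{proof}

\section{Main results for projective varieties}

\subsection{Holomorphic forms}

\begin{proposition}\label{forms}
Let $k\geq1$. If $X$ carries a holomorphic $k$-form which is not decomposable,
then $(k-1)!$ divides $\nu(X)$.
\end{proposition}
\begin{proof}
By Serre duality, there is a nonzero $\gamma\in H^{n-k,n}$ orthogonal to all
decomposable $k$-forms. For reasons of type, $\gamma$ is then orthogonal to all
decomposable classes. Lemma~\ref{linear}(i), applied to $Z=\nu(X)[\Delta]$, gives
$\Theta(\gamma)=\nu(X)\gamma$. Now apply Proposition~\ref{key} with $b=n$ and
$S=0$. This is allowed because $H^{*,n+i}=0$ for $i\geq1$.
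\end{proof}

\subsection{Hodge structures}

\begin{proposition}\label{top}
Let $S\subsetneq H^*(X,\Q)$ be a sub-Hodge structure such that $S_\C$ is a stable
subalgebra of $H$. Let $2n-m$ be the largest degree in which $S$ differs from
$H^*(X,\Q)$, and let $T\subset H^m(X,\Q)$ be the orthogonal complement of
$S^{2n-m}$. If $T^{p,q}\neq0$ and $p\geq1$, then $(p-1)!$ divides $\nu(X)$.
\end{proposition}
\begin{proof}
The subalgebra $S$ contains the class of a point, so $m\geq1$. The space
$H^{n-p,n-q}/S_\C^{n-p,n-q}$ is dual to $T^{p,q}$, hence is nonzero. By
Lemma~\ref{linear}(ii), applied to $Z=\nu(X)[\Delta]$, the operator $\Theta$ acts
on this space as multiplication by $\nu(X)$. By the choice of $m$, $S_\C$
contains $H^{n-p+i,\,n-q+i}$ for all $i\geq1$. So Proposition~\ref{key} applies,
with $k=p$ and $b=n-q$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and \ref{general}]
Suppose that $(k-1)!$ does not divide $\nu(X)$. Then neither does $(p-1)!$, for
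any $p\geq k$. So Theorem~\ref{general}(a) follows from Proposition~\ref{forms}.

Let $\cC$ be the tensor category described in Theorem~\ref{general}(b). Let $S$
be the largest sub-Hodge structure of $H^*(X,\Q)$ which belongs to $\cC$. Cup
products and algebraic correspondences are morphisms of Hodge structures, up to
twist. So $S_\C$ is a stable subalgebra.

Suppose that $S\neq H^*(X,\Q)$, and let $m$ and $T$ be as in
Proposition~\ref{top}. Every type $(p,q)$ of $T$ has $p<k$. By Hodge symmetry, it
also has $q<k$. So $T$ is one of the generators of $\cC$, and
$$
H^{2n-m}(X,\Q)/S^{2n-m}\cong T^\vee(-n)
$$
belongs to $\cC$. By semisimplicity, $H^{2n-m}(X,\Q)$ belongs to $\cC$, contrary
to the choice of $m$. This proves Theorem~\ref{general}(b).

\smallskip

Now suppose that $\nu(X)$ is odd, as it is when (D) holds. We may take $k=3$,
which gives Theorem~\ref{main}(a).

The sub-Hodge structures with $p,q\leq2$ lie in $H^0$, $H^1$, $H^2$, the largest
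sub-Hodge structure $N\subset H^3$ of type $\{(2,1),(1,2)\}$, and the space of
Hodge classes in $H^4$. The first and the last of these are sums of Tate
structures. This gives the second assertion of Theorem~\ref{main}(b).

For the first assertion, choose a smooth projective surface $\Sigma_1$ such that
$H^i(X,\Q)$ embeds in $H^i(\Sigma_1,\Q)$ for $i\leq2$. One can take a linear
section if $n\geq2$, and $X\times\bP^1$ if $n=1$. The twist $N(1)$ is the $H^1$
of an abelian variety, hence a summand of $H^1(C,\Q)$ for some smooth projective
curve $C$. Choose finite surjective maps from $\Sigma_1$ and from $C\times\bP^1$
to $\bP^2$. Let $\Sigma$ be a resolution of a two-dimensional component of their
fibre product. It maps onto both surfaces, so $H^1(X,\Q)$, $H^2(X,\Q)$ and $N(1)$
all embed in $H^*(\Sigma,\Q)$. The dual of a pure polarizable Hodge structure is
a twist of it, and the K\"unneth formula finishes the proof of (b).

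For (c), let $S$ be the span of the algebraic classes, and suppose that
$S\neq H^*(X,\Q)$. By the hypothesis and the hard Lefschetz theorem, $S$ contains
all classes of degree $\geq2n-4$. So $m\geq5$ in Proposition~\ref{top}, and by
Hodge symmetry $T$ has a type $(p,q)$ with $p\geq3$. Then $\nu(X)$ is even, a
contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{exact}]
One implication is Theorem~\ref{main}(b). Conversely, let
$\Sigma_1,\ldots,\Sigma_r$ be smooth projective surfaces. By \cite{PSP},
Theorem 1(a), there are birational morphisms $\Sigma_i'\to\Sigma_i$ such that the
$\Sigma_i'$ have (D). Then $\prod\Sigma_i'$ has (D), and its cohomology contains
that of $\prod\Sigma_i$.
\end{proof}

\begin{remark}
Theorem~\ref{main}(b) concerns Hodge structures, and we do not prove
unconditionally that it is realized by algebraic cycles. However, only two cases
of the Hodge conjectures are missing. Let $S$ be the span of the images of all
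algebraic correspondences from products of surfaces to $X$. It is a stable
subalgebra, and it contains $H^{2n-1}$ and $H^{2n-2}$ by the Lefschetz hyperplane
theorem. If $\nu(X)$ is odd and $S\neq H^*(X,\Q)$, then Proposition~\ref{top}
shows that $T$ has type $\{(2,1),(1,2)\}$ or $(2,2)$. So $S=H^*(X,\Q)$ as soon as
$X$ satisfies the Hodge conjecture in degree $2n-4$, and the general Hodge
conjecture for sub-Hodge structures of level one in degree $2n-3$.
\end{remark}

\begin{remark}
The conditions in Theorem~\ref{main} are not sufficient for a given variety to
have (D). Every surface satisfies them, whereas a general projective K3 surface
fails to have (D) \cite{PSP}. We do not know whether $H^3$ is really needed in
the second assertion of Theorem~\ref{main}(b).
\end{remark}

\subsection{Some varieties for which (D) fails}

\begin{proof}[Proof of Theorem~\ref{fails}]
(a) The algebra of holomorphic forms is a birational invariant. So $X'$ has a
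nonzero $n$-form, and it has no nonzero decomposable one. By
Proposition~\ref{forms}, $(n-1)!$ divides $\nu(X')$. The opposite divisibility
always holds.

\smallskip

(b) Let $P\subset H^n(X,\Q)$ be the primitive cohomology, and let $\mathfrak g$
be the Lie algebra of its Mumford--Tate group. As $X$ is very general, this group
contains a subgroup of finite index of the monodromy group (\cite{De},
Proposition 7.5). By \cite{Be2}, it follows that $\mathfrak g$ contains
$\mathfrak{sp}(P)\cong(\Sym^2P)(n)$ if $n$ is odd, and
$\mathfrak{so}(P)\cong(\bigwedge^2P)(n)$ if $n$ is even. In particular, $P$ is
irreducible. Both $P^{n,0}$ and $P^{n-1,1}$ are nonzero. So the Hodge structure
$\mathfrak g\subset\End(P)$ has a component of type $(n,-n)$ if $n$ is odd, and
of type $(n-1,1-n)$ if $n$ is even. In both cases it has a type $(i,-i)$ with
$i\geq3$.

Suppose that a smooth projective variety $X'$ with (D) dominates $X$. The graph
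of the map induces a morphism of Hodge structures $P\to H^n(X',\Q)$. It is
nonzero on $n$-forms, hence injective. By Theorem~\ref{main}(b), $P$ lies in the
tensor category generated by $B=H^1(\Sigma,\Q)\oplus H^2(\Sigma,\Q)$ for some
surface $\Sigma$. Therefore the Hodge structure $\mathfrak g$ is a quotient of
the Lie algebra of the Mumford--Tate group of $B$. That Lie algebra lies in
$\End H^1(\Sigma,\Q)\oplus\End H^2(\Sigma,\Q)$, where only the types $(i,-i)$
with $|i|\leq2$ occur. This is a contradiction.

\smallskip

(c) Write $H=\C[h]\oplus P$, where $h$ is the hyperplane class and $P\subset H^n$
is the primitive part. We have $hP=0$ and $\td(X)\in\C[h]$. The decomposable
classes of degree $n$ lie in $\C[h]$, so they are orthogonal to $P$. Suppose that
$[\Delta]=c_n(\E)$.

We claim that there is a nonzero $\gamma\in P$ with $\ch(\E)_*\gamma\in P$. If
$P$ contains a nonzero class of type $(a,b)$ with $a\neq b$, this class will do,
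because $\ch(\E)_*$ preserves $a-b$. Otherwise, by Rapoport's list \cite{Rp}, $X$
is an even dimensional intersection of two quadrics. Then $\dim P=n+3$, while the
condition $\ch(\E)_*\gamma\in P$ amounts to $n+1$ linear equations. The claim
follows.

For such a $\gamma$, the class $\ch_j(\E)_*\gamma$ has degree $2j-n$, so it
vanishes unless $j=n$. Also $\gamma\cdot\td(X)=\gamma$. Lemma~\ref{linear}(i) and
\eqref{theta1} now give
$$
\gamma=(-1)^{n-1}(n-1)!\;\Phi_\E(\gamma).
$$
Descend to a finite extension of $\Q_2$. By Proposition~\ref{lattice}, the
rational eigenvalues of $\Phi_\E$ lie in $\Z_{(2)}$. But $1/(n-1)!\notin\Z_{(2)}$
for $n\geq3$.
\end{proof}

\section{The affine case}

On an open subset of $X$, the diagonal is only determined up to cycles supported
on the boundary. These are invisible to forms of top degree, so
Proposition~\ref{key} still applies.

\begin{proof}[Proof of Theorem~\ref{affine}]
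Let $\eta\in U_K=\Spec A_K$ be the point defined by $M$. It is the generic point
of the diagonal. Suppose that a projective module $Q$ of rank $n$ maps onto an
$M$-primary ideal of colength $\mu$. Then the dual bundle $Q^*$ has a section
whose zero scheme is supported at $\eta$ and has length $\mu$. Hence
$$
c_n(Q^*)=\mu[\eta]\quad\text{in }CH_0(U_K)
$$
(\cite{F}, Proposition 14.1).

The scheme $U_K$ is the inverse limit of the open subsets $U\times U'$ of the
smooth variety $X\times X$, where $U'$ runs through the nonempty affine open
subsets of $X$. So the class of $Q^*$ is the restriction of a class
$V\in K_0(X\times X)$. By the localization sequence for Chow groups,
$$
c_n(V)=\mu[\Delta]+\sum_im_i[W_i]\quad\text{in }CH^n(X\times X),
$$
where each $W_i$ is an $n$-dimensional subvariety which fails to dominate at
least one of the two factors.

We claim that $[W_i]_*$ vanishes on $H^{0,n}$. Let $q_1,q_2$ be the maps from a
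resolution of $W_i$ to the two factors, so that $[W_i]_*=q_{1*}q_2^*$. If $q_2$
is not dominant, then $q_2^*$ kills $H^{n,0}$, and hence its conjugate $H^{0,n}$.
If $q_1$ is not dominant, then the transpose $q_{2*}q_1^*$ kills $H^{n,0}$, which
is dual to $H^{0,n}$. This proves the claim.

The class $V$ is a difference of vector bundles, so $Z=c_n(V)$ is a Chern
polynomial. By the claim, it acts on $H^{0,n}$ as multiplication by $\mu$. By the
hypothesis on $X$, there is a nonzero $\gamma\in H^{0,n}$ orthogonal to all
decomposable classes. Lemma~\ref{linear}(i) gives $\Theta(\gamma)=\mu\gamma$.
Proposition~\ref{key}, with $k=b=n$ and $S=0$, shows that $(n-1)!$ divides $\mu$.

Since $n\geq3$, the value $\mu=1$ is excluded. If $U$ had (D), then restricting
the bundle and its section from $U\times U$ to $U_K$ would give a surjection from
a projective module of rank $n$ onto $M$. So $U$ does not have (D).
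\end{proof}

\begin{remark}
The number $(n-1)!$ in Theorem~\ref{affine} is optimal. Let $f_1,\ldots,f_n\in M$
generate $M/M^2$. The ideal $(f_1,\ldots,f_{n-1})+M^{(n-1)!}$ has colength
$(n-1)!$, and by a theorem of Boraty\'nski \cite{Bo} it is a quotient of a
projective module of rank $n$.
\end{remark}

\begin{thebibliography}{SGA6}

\bibitem[Ad]{Ad} J. F. Adams, \emph{On Chern characters and the structure of the
unitary group}, Proc. Cambridge Philos. Soc. 57 (1961), 189--199.

\bibitem[Be1]{Be1} A. Beauville, \emph{Sur la cohomologie de certains espaces de
modules de fibr\'es vectoriels}, in: Geometry and analysis (Bombay, 1992), Tata
Inst. Fund. Res., 1995, 37--40.

\bibitem[Be2]{Be2} A. Beauville, \emph{Le groupe de monodromie des familles
universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in
Math. 1194, Springer, 1986, 8--18.

\bibitem[BS]{BS} I. Biswas, S. K. Singh, \emph{Diagonal property of the symmetric
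product of a smooth curve}, arXiv:1502.07626.

\bibitem[Bo]{Bo} M. Boraty\'nski, \emph{A note on set-theoretic complete
intersection ideals}, J. Algebra 54 (1978), 1--5.

\bibitem[Ca]{Ca} A. C\u ald\u araru, \emph{The Mukai pairing II: the
Hochschild--Kostant--Rosenberg isomorphism}, Adv. Math. 194 (2005), 34--66.

\bibitem[Deb]{Deb} O. Debarre, \emph{The diagonal property for abelian
varieties}, Contemp. Math. 465 (2008), 45--50.

\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil pour les surfaces K3},
Invent. Math. 15 (1972), 206--226.

\bibitem[ES]{ES} G. Ellingsrud, S. A. Str{\o}mme, \emph{Towards the Chow ring of
the Hilbert scheme of $\bP^2$}, J. Reine Angew. Math. 441 (1993), 33--44.

\bibitem[F]{F} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[Ka]{Ka} S. Kaji, \emph{Representing a point and the diagonal as zero
loci in flag manifolds}, arXiv:1807.09375.

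\bibitem[KP]{KP} S. Kaji, P. Pragacz, \emph{Diagonals of flag bundles},
arXiv:1503.03217.

\bibitem[Ke1]{Ke1} B. Keller, \emph{On the cyclic homology of ringed spaces and
schemes}, Doc. Math. 3 (1998), 231--259.

\bibitem[Ke2]{Ke2} B. Keller, \emph{On the cyclic homology of exact categories},
J. Pure Appl. Algebra 136 (1999), 1--56.

\bibitem[KS]{KS} M. Kerz, F. Strunk, \emph{On the vanishing of negative homotopy
$K$-theory}, J. Pure Appl. Algebra 221 (2017), 1641--1644.

\bibitem[Lo]{Lo} J.-L. Loday, \emph{Cyclic homology}, 2nd ed., Springer, 1998.

\bibitem[MS]{MS} E. Macr\`i, P. Stellari, \emph{Infinitesimal derived Torelli
theorem for K3 surfaces}, Int. Math. Res. Not. (2009), 3190--3220;
arXiv:0804.2552.

\bibitem[Mk]{Mk} E. Markman, \emph{Generators of the cohomology ring of moduli
spaces of sheaves on symplectic surfaces}, J. Reine Angew. Math. 544 (2002),
61--82.

\bibitem[MV]{MV} O. Martin, C. Vial, \emph{Effective zero-cycles and the
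Bloch--Beilinson filtration}, arXiv:2208.10026.

\bibitem[Mu]{Mu} M. P. Murthy, \emph{Zero cycles and projective modules}, Ann. of
Math. 140 (1994), 405--434.

\bibitem[PSP]{PSP} P. Pragacz, V. Srinivas, V. Pati, \emph{Diagonal subschemes
and vector bundles}, Pure Appl. Math. Q. 4 (2008), 1233--1278.

\bibitem[Ra]{Ra} A. C. Ramadoss, \emph{The Mukai pairing and integral transforms
in Hochschild homology}, Mosc. Math. J. 10 (2010), 629--645; arXiv:0805.1760.

\bibitem[Rp]{Rp} M. Rapoport, \emph{Compl\'ement \`a l'article de P. Deligne ``La
conjecture de Weil pour les surfaces K3''}, Invent. Math. 15 (1972), 227--236.

\bibitem[RG]{RG} M. Raynaud, L. Gruson, \emph{Crit\`eres de platitude et de
projectivit\'e}, Invent. Math. 13 (1971), 1--89.

\bibitem[Sch]{Sch} C. Schoen, \emph{Varieties dominated by product varieties},
Internat. J. Math. 7 (1996), 541--571.

\bibitem[SGA6]{SGA6} P. Berthelot, A. Grothendieck, L. Illusie, \emph{Th\'eorie
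des intersections et th\'eor\`eme de Riemann--Roch}, Lecture Notes in Math. 225,
Springer, 1971.

\bibitem[TT]{TT} R. W. Thomason, T. Trobaugh, \emph{Higher algebraic $K$-theory
of schemes and of derived categories}, in: The Grothendieck Festschrift III,
Birkh\"auser, 1990, 247--435.

\bibitem[WG]{WG} C. Weibel, S. Geller, \emph{\'Etale descent for Hochschild and
cyclic homology}, Comment. Math. Helv. 66 (1991), 368--388.

\end{thebibliography}
\end{document}
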